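\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\con}{\leftrightarrow}
\newcommand{\free}{{\mathrm{free}}}
\def\av#1{\langle#1\rangle}

\begin{document}

\title[The critical Ising model on a book]
{The critical Ising model on a book.\\ Three pages order at every coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}\label{sec:intro}

The planar Ising model has no spontaneous magnetization at its critical
temperature, even if the couplings along one line are changed \cite{Ba,MP}.
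Physicists expect a different behavior when $N\ge3$ half-planes are glued along
a common line, like the pages of a book along its spine. In 1991 Igl\'oi,
Turban and Berche \cite{ITB} and Cardy \cite{Ca} predicted that the spine is
then magnetized at the bulk critical temperature, however weakly the pages are
attached. The same model appears in the study of R\'enyi entropies \cite{SMP}
and, in its quantum version, as a Kondo problem \cite{Ts}.

The prediction rests on perturbation theory. A spin on a free boundary has
dimension $1/2$, so the coupling $\kappa$ between two pages is marginal. To
second order it changes with the length scale $L$ according to
\begin{equation}\label{eq:oneloop}
\frac{d\kappa}{d\log L}~=~\mathrm{const}\cdot(N-2)\,\kappa^2~.
\end{equation}
This suggests that order sets in at the scale $\exp(\mathrm{const}/\kappa)$.
But even if \eqref{eq:oneloop} is granted, it says only that a small coupling
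grows. It does not exclude that the growth stops at an intermediate fixed point.

The best rigorous results we know of are due to Duminil-Copin, Garban and
Tassion \cite{DGT}. They proved that the spine is magnetized if the number of
pages is large enough, and also for three pages if the coupling along the spine
is large enough. In both cases a large parameter starts a multiscale induction.
Their theorems cover neither the three-page book with all couplings equal, nor
three weakly attached pages.

In this paper we prove the prediction for every $N\ge3$ and all couplings. We
also confirm the predicted essential singularity: for three pages and small
$\kappa$, the logarithm of the magnetization is of order $-1/\kappa$.

Our tool is the main construction of Smirnov's paper \cite{Sm}. The square of
the discrete holomorphic fermion has a primitive $H$, which is superharmonic on
one of the two sublattices. A book is not planar and has no such primitive.
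However, once the spine is frozen, each page is a planar model in a boundary
field of irregular sign, and there $H$ exists. Its boundary values are minus the
\emph{squares} of disorder correlations. After averaging over the spine, such a
square becomes a disorder line drawn in two pages. A change of variables moves
that line into the one remaining page, where it is small as soon as the pages
are well connected. This is how the factor $N-2$ enters.

We use the superharmonicity of $H$ twice. First, it gives an inequality of the
form \eqref{eq:oneloop} which is valid at all values of the coupling. Second, it
shows that the effective field created by the spine is rarely small, and so
keeps its sign from one scale to the next.

Several ingredients come from earlier work. We write the fermion in the
order--disorder notation of Kadanoff and Ceva \cite{KC}; see \cite{CCK} for its
equivalence with the observable of \cite{Sm}. The treatment of wired sides is a
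simplified form of the boundary modification of Chelkak and Smirnov \cite{CS}.
Duminil-Copin, Hongler and Nolin \cite{DHN} used $H$ to bound connection
probabilities, and we rely on their estimates. The boundary values of our
fermion are a lattice version of the boundary fermion of Chatterjee and
Zamolodchikov \cite{CZ}. A product of two of them plays the role of the impurity
spin in Tsvelik's description \cite{Ts}. Boundary fields of irregular sign are
controlled with the inequality of Ding, Song and Sun \cite{DSS}.

The results are stated in Section~\ref{sec:results}. In Section~\ref{sec:fermi}
we study one page in an arbitrary boundary field. In Section~\ref{sec:flow} we
put three pages together and follow the growth of the coupling. Long-range order
is deduced in Section~\ref{sec:order}. The quoted estimates for the Ising model
and two of their consequences are in Appendix~\ref{sec:apriori}, and the random
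walk estimates are in Appendix~\ref{sec:walk}.

\section{Statement of results}\label{sec:results}

A \emph{page} is a copy of $\HH=\ZZ\times\{1,2,\dots\}$ with the nearest
neighbor coupling $\beta_c=\frac12\log(1+\sqrt2)$. The \emph{book} consists of
$N$ pages and a \emph{spine} of spins $\eta_j$, $j\in\ZZ$. The spin $\eta_j$ is
joined to the vertex $(j,1)$ of each page by an edge with coupling $h>0$, which
we call a \emph{stitch}. It is joined to $\eta_{j+1}$ by an edge with coupling
$J\ge0$. The homogeneous book has $h=J=\beta_c$. For small $h$, the coupling
$\kappa$ between two pages is about $h^2$.

We write $\av{\cdot}^\free$ and $\av{\cdot}^+$ for the infinite volume states
with free and plus boundary conditions, and put $m^*:=\av{\eta_0}^+$. Both
states are invariant under translations along the spine. Intervals are intervals
of integers and distances are in the maximum norm. The letters $c$ and $C$
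denote positive absolute constants, which may change from line to line.

For a finite graph $G$ with couplings $J_e\ge0$, let $\phi_G$ be the random
cluster measure with edge weights $1-e^{-2J_e}$ and cluster weight $2$, see
\cite{Gr}. Wiring is always done by merging vertices. The measure $\phi_G$ is
positively associated, it increases when edges are added or vertices are merged,
and $\av{\sigma_u\sigma_v}=\phi_G(u\con v)$. If $Z_F$ is the Ising partition
function with the couplings on a set $F$ of edges reversed, the same expansion
gives
\begin{equation}\label{eq:disorder}
Z_F/Z_\emptyset~=~\phi_G\big(\text{every open cycle has an even number of edges in }F\big)~.
\end{equation}

The main case is $N=3$, $J=0$. The \emph{book over} a set $R\subset\HH$ then
consists of three copies of $R$, the spins $\eta_j$ with $(j,1)\in R$, and their
stitches. Put $\Lambda_r:=(-r,r]\times[1,r]$.

\begin{defi}
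A cycle is \emph{twisted at $s$} if it contains an odd number of stitches of the
third page with $j\le s$. We denote by $\pi(r)$ the probability that the book
over $\Lambda_r$ contains an open cycle twisted at $0$.
\end{defi}

Every cycle contains an even number of stitches of the third page, so one could
equally count those with $j>s$. The function $\pi$ is non-decreasing. In
Section~\ref{sec:flow} we prove the following

\begin{prop}\label{prop:screen}
Let $N=3$, $J=0$, and let $h$ be small enough. Then there is a scale
$1\le L_0\le\exp(C/h^2)$ such that for all $r\ge1$
$$1-\pi(r)~\le~C\,(L_0/r)^{c}~.$$
\end{prop}

From this we deduce the main result in Section~\ref{sec:order}:

\begin{thm}\label{thm:main}
For all $N\ge3$, $h>0$, $J\ge0$ and $r\in\ZZ$,
\begin{equation}\label{eq:lro}
\av{\eta_0\eta_r}^\free~\ge~\exp\big(-C/\min(h,1)^2\big)~.
\end{equation}
In particular $m^*>0$. If $N=3$, $J=0$ and $h$ is small enough, then
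\begin{equation}\label{eq:kondo}
\exp(-C/h^2)~\le~m^*~\le~\exp(-c/h^2)~.
\end{equation}
\end{thm}

\begin{rem}
Two pages form a plane with a defect line, which is not magnetized
\cite{Ba,MP}, so the condition $N\ge3$ is optimal. There is no magnetization
above the critical temperature, see \cite{DGT}. Thus the phase transition on the
homogeneous book with three pages is discontinuous.
\end{rem}

By Griffiths' inequalities, correlations increase with $N$, $h$ and $J$. So from
now on \emph{we assume that $N=3$, $J=0$ and $h$ is small}.

We do not determine the constant in the exponent in \eqref{eq:kondo}, nor the
best exponent in Proposition~\ref{prop:screen}. The picture of \cite{Ca,Ts}
suggests the following, which we leave open.

\begin{conj}
The quantity $h^2\log m^*$ has a limit as $h\to0$. For fixed $h$, the
probability $1-\pi(r)$ is comparable to $r^{-1/2}$.
\end{conj}

\section{Fermions in a boundary field}\label{sec:fermi}

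In this section there is only one page and no averaging over the spine.

Take the square $\{1,\dots,n\}^2$ with the coupling $\beta_c$. Merge the
vertices just outside its left, top and right sides into one vertex $B$, whose
spin is summed over. We call the result the \emph{wired square}. Let
$g=(g_1,\dots,g_n)$ be arbitrary real numbers. We impose the field $g_j$ at
$(j,1)$ by joining this vertex, with the coupling $g_j$, to a vertex $A$ with
$\sigma_A=+1$. Let $Z(g)$ be the partition function, so that $Z(-g)=Z(g)$.
Denote by $g^s$ the field obtained by reversing $g_1,\dots,g_s$, and put
\begin{equation}\label{eq:ma}
m~:=~\av{\sigma_B}~,\qquad a(s)~:=~Z(g^s)/Z(g)~,\quad 0\le s\le n~.
\end{equation}

We label the faces by pairs $(s,y)$ with $0\le s,y\le n$. For $y\ge1$, the face
$(s,y)$ is the unit square with lower left corner $(s,y)$. The \emph{bottom
face} $(s,0)$, which we denote simply by $s$, lies below the edge from $(s,1)$
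to $(s+1,1)$ and is incident to $A$. Two faces are neighbors if they are
separated by an edge, so the faces form the grid $\{0,\dots,n\}^2$.

Let $\gamma$ be a path in this grid from the bottom face $0$ to a face $f$.
Put
$$\mu_\gamma~:=~\exp\Big(-2\sum_{e=uu'}J_e\,\sigma_u\sigma_{u'}\Big)~,$$
where the sum is over the edges which $\gamma$ crosses an odd number of times.
For a vertex $v$ incident to $f$, the \emph{fermion} is
$$X(v,f)~:=~\av{\sigma_v\,\mu_\gamma}~.$$
A change of $\gamma$ is compensated by flipping the spins enclosed between the
two paths. So $X(v,f)^2$ does not depend on $\gamma$. Taking $\gamma$ along the
bottom row, we find
\begin{equation}\label{eq:values}
X(A,s)~=~a(s)~,\qquad X(B,0)~=~m~.
\end{equation}

Now continue $\gamma$ across an edge $e=vv'$ from $f$ to $f'$. This multiplies
$\mu_\gamma$ by $\cosh2J_e-\epsilon\,\sigma_v\sigma_{v'}\sinh2J_e$, where
$\epsilon=-1$ if $\gamma$ crosses $e$ an odd number of times and $\epsilon=1$
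otherwise. Hence
\begin{equation}\label{eq:boost}
\begin{aligned}
X(v,f')&=\cosh(2J_e)\,X(v,f)-\epsilon\sinh(2J_e)\,X(v',f)~,\\
X(v',f')&=\cosh(2J_e)\,X(v',f)-\epsilon\sinh(2J_e)\,X(v,f)~.
\end{aligned}
\end{equation}

The next two lemmas correspond to Lemmas 3.6 and 3.8 of \cite{Sm}. We give the
proofs in order to show that the field plays no role in them.

\begin{lem}\label{lem:H}
There is a function $H$ on vertices and faces such that $H(A)=0$ and
\begin{equation}\label{eq:H}
H(v)-H(f)~=~X(v,f)^2
\end{equation}
whenever $v$ is incident to $f$. It satisfies
$$H(s)=-a(s)^2\quad(0\le s\le n)~,\qquad H(B)=-(1-m^2)~.$$
\end{lem}

\begin{proof}
Each edge $vv'$ between faces $f$ and $f'$ defines a quadrilateral $vfv'f'$, and
these quadrilaterals tile a disk. By \eqref{eq:boost},
$$X(v,f')^2-X(v',f')^2~=~X(v,f)^2-X(v',f)^2~.$$
So the increments \eqref{eq:H} add up to zero around each quadrilateral, and $H$
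exists. Its values follow from \eqref{eq:values} and $a(0)=1$.
\end{proof}

\begin{lem}\label{lem:super}
For every face $f$ outside the bottom row,
$$\sum_{f'\text{ neighbor of }f}\big(H(f')-H(f)\big)~\le~0~.$$
\end{lem}

\begin{proof}
Fix a path $\gamma$ ending at $f$. Let $v_0,\dots,v_3$ be the corners of the
unit square $f$ in cyclic order, some of which may be $B$, and put
$X_i:=X(v_i,f)$. Let $\epsilon_i$ be the sign in \eqref{eq:boost} for the side
$v_iv_{i+1}$. If both ends of this side are $B$, then it is not an edge, and we
put $\epsilon_i=1$. Define
$$q_i~:=~X_i^2+X_{i+1}^2-2\sqrt2\,\epsilon_i\,X_iX_{i+1}~.$$
We have $\cosh2\beta_c=\sqrt2$ and $\sinh2\beta_c=1$. So if the side is an edge,
with the face $f'$ behind it, then
$$H(f')-H(f)~=~X_i^2-\big(\sqrt2X_i-\epsilon_iX_{i+1}\big)^2~=~-q_i~.$$
If it is not an edge, then $q_i=(2-2\sqrt2)X_i^2\le0$. Therefore it is enough to
show that $q_0+q_1+q_2+q_3\ge0$.

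The path $\gamma$ starts outside $f$ and ends in $f$, so
$\epsilon_0\epsilon_1\epsilon_2\epsilon_3=-1$. Changing the signs of some $X_i$,
we may assume that $\epsilon_0=\epsilon_1=\epsilon_2=1$ and $\epsilon_3=-1$.
With $X_4:=-X_0$ and $X_{-1}:=-X_3$, expanding the squares gives
$$\sum_{i=0}^3q_i~=~\sum_{i=0}^3\Big(X_i-\frac{X_{i-1}+X_{i+1}}{\sqrt2}\Big)^2~\ge~0~.\qedhere$$
\end{proof}

For $1\le y\le n$, start a simple random walk on the grid of faces at $(0,y)$.
Let $\nu_y(s)$ be the probability that it first reaches the bottom row at $s$.
This probability measure does not depend on the field.

\begin{prop}\label{prop:key}
For every field $g$ and every $1\le y\le n$,
\begin{equation}\label{eq:key}
1-m^2~\le~\sum_{s=0}^n\nu_y(s)\,a(s)^2~.
\end{equation}
\end{prop}

\begin{rem}
For $g=0$ both sides are equal to $1$. In general, if reversing the field to the
left of a typical point is costly, then the field almost determines the spin
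$\sigma_B$. It is important for Section~\ref{sec:flow} that no constant is lost
in \eqref{eq:key}.
\end{rem}

\begin{proof}
The face $f=(0,y)$ is incident to $B$, so $H(B)\ge H(f)$ by \eqref{eq:H}. By
Lemma~\ref{lem:super} and the minimum principle,
$H(f)\ge\sum_s\nu_y(s)H(s)$. Now insert the values from Lemma~\ref{lem:H}.
\end{proof}

\section{Two pages against one}\label{sec:flow}

In this section we prove Proposition~\ref{prop:screen}.

Let $L=4^k$ with $k\ge2$. We define a finite book $\MM_L$. Each of its pages is
the square $(-2L,2L]\times[1,4L]$. The first two are wired squares, with
separate vertices $B_1$ and $B_2$, while the third has free boundary. The spine
and the stitches are present only over $I:=(-L,L]$. The effective coupling at
the scale $L$ will be measured by
$$\eps(L)~:=~\av{\sigma_{B_1}\sigma_{B_2}}_{\MM_L}~=~\phi_{\MM_L}(B_1\con B_2)~.$$

Given $\eta$, the pages are independent, and each of them is in the field equal
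to $h\eta_j$ on $I$ and to zero elsewhere. We use the notation of
Section~\ref{sec:fermi} for this field, translated by $2L$ to the left. Then
$\eps(L)=\EE[m^2]$, where $\EE$ is the average over $\eta$ in $\MM_L$.

\begin{lem}\label{lem:up}
We have $\eps(L)\ge c\,\pi(L/2)$.
\end{lem}

\begin{rem}
If the third page is removed, the computation below gives $\EE[a(s)^2]=1$, and
\eqref{eq:key} says nothing. This is why the argument does not apply to two
pages.
\end{rem}

\begin{proof}
Let $Z(\eta)$ and $Z_0(\eta)$ be the partition functions of a wired and of a
free page. The law of $\eta$ is proportional to $Z(\eta)^2Z_0(\eta)$. Denote by
$\eta^s$ the spine with the spins at $j\le s$ reversed. The substitution
$\eta\mapsto\eta^s$ gives
$$\EE\big[a(s)^2\big]
~=~\frac{\sum_\eta Z(\eta^s)^2\,Z_0(\eta)}{\sum_\eta Z(\eta)^2\,Z_0(\eta)}
~=~\frac{\sum_\eta Z(\eta)^2\,Z_0(\eta^s)}{\sum_\eta Z(\eta)^2\,Z_0(\eta)}~.$$
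By \eqref{eq:disorder}, the last ratio is the probability that no open cycle is
twisted at $s$. So the average of \eqref{eq:key} with $y=4L$ reads
$$\eps(L)~\ge~\sum_s\nu_{4L}(s)\,\phi_{\MM_L}\big(\text{some open cycle is twisted at }s\big)~.$$
If $|s|\le L/2$, then $\MM_L$ contains the book over $\Lambda_{L/2}+(s,0)$, and
the probability on the right is at least $\pi(L/2)$. By Lemma~\ref{lem:walk},
these $s$ have total weight at least $c$.
\end{proof}

In the other direction, two connections between pages produce a twisted cycle.

\begin{lem}\label{lem:down}
The book over $\Lambda_{20L}\setminus\Lambda_{5L}$ contains an open cycle
twisted at $0$ with probability at least $c\,\eps(L)^2$.
\end{lem}

\begin{proof}
Let $R:=(-\frac32L,\frac32L]\times[1,L]$, and let $\partial R$ be the union of
its left, top and right sides. The \emph{core} of $\MM_L$ consists of the three
copies of $R$, the spine and the stitches. Let $\mathcal A_{pq}$ be the event
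that an open path in the core joins the copies of $\partial R$ in the pages $p$
and $q$. Put $\mathcal A:=\mathcal A_{12}\cup\mathcal A_{13}\cup\mathcal A_{23}$.

An open path from $B_1$ to $B_2$ has two consecutive visits to copies of
$\partial R$ which lie in different pages. Between these visits it stays in the
core. Hence $\phi_{\MM_L}(\mathcal A)\ge\eps(L)$.

We first remove the wiring. Let $\MM_L^0$ be $\MM_L$ with $B_1$ and $B_2$
deleted. Given the configuration in the core, by (A1) of
Appendix~\ref{sec:apriori} the clusters of $B_1$ and $B_2$ avoid the core with
probability at least $c$. Given such clusters, the remaining configuration is
the random cluster model on a subgraph of $\MM_L^0$. Since $\mathcal A$ is
increasing, we get $\phi_{\MM_L^0}(\mathcal A)\ge c\,\eps(L)$. The three pages
of $\MM_L^0$ are identical, so
$$\phi_{\MM_L^0}(\mathcal A_{13})~\ge~c\,\eps(L)~.$$

The book over $\Lambda_{20L}\setminus\Lambda_{5L}$ contains the translates of
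$\MM_L^0$ by $-10L$ and by $10L$. We ask that $\mathcal A_{13}$ occur in both of
them. We also ask that each of the pages $1$ and $3$ contain a connected open
set which includes, in both translates of $R$, a half-circuit separating
$I\times\{1\}$ from $\partial R$. Such a set is formed by crossings of a bounded
number of rectangles of bounded aspect ratio. By (A1), monotonicity and positive
association, all these events occur together with probability at least
$c\,\eps(L)^2$.

The path given by $\mathcal A_{13}$ joins $\partial R$ to $I\times\{1\}$ in each
of the pages $1$ and $3$, so it meets both half-circuits. We can therefore go
from page $1$ to page $3$ inside the left translate, move to the right within
page $3$, return to page $1$ inside the right translate, and move back within
page $1$. The first leg uses an odd number of stitches of the third page, all
with $j\le0$. The other legs use none with $j\le0$. So this closed walk contains
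a cycle twisted at $0$.
\end{proof}

We also need an initial value for the coupling.

\begin{lem}\label{lem:seed}
There is $c_0>0$ such that $\eps(L)\ge c\,h^2$ whenever $h^2\log L\le c_0$.
\end{lem}

\begin{proof}
Put $Y:=\sum_{j\in I}\eta_j$. By Griffiths' inequalities and (A2), for $j\in I$
$$\EE[m\,\eta_j]~=~\av{\sigma_{B_1}\eta_j}_{\MM_L}~\ge~c\,h\,L^{-1/2}~.$$
By Griffiths' inequalities and Lemma~\ref{lem:susc}, we have $\EE[Y^2]\le4L$ if
$c_0$ is small. So the Cauchy--Schwarz inequality gives
$$\eps(L)~=~\EE[m^2]~\ge~\frac{\EE[mY]^2}{\EE[Y^2]}~\ge~c\,h^2~.\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:screen}]
Put $\eps_k:=\eps(4^k)$ and $S_n:=\sum_{k=2}^n\eps_k^2$. The books of
Lemma~\ref{lem:down} with $L=4^2,\dots,4^n$ are disjoint and lie in the book
over $\Lambda_{20\cdot4^n}$. The measure on the latter dominates the product of
their measures. Therefore
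\begin{equation}\label{eq:pi}
1-\pi(20\cdot4^n)~\le~\exp(-c\,S_n)~.
\end{equation}
Since $4^{n+3}/2\ge20\cdot4^n$, Lemma~\ref{lem:up} gives
\begin{equation}\label{eq:flow}
\eps_k~\ge~c\,\min(S_n,1)\qquad\text{for all }k\ge n+3~.
\end{equation}
This is our substitute for the integrated form of \eqref{eq:oneloop}.

By Lemma~\ref{lem:seed} we have $\eps_k\ge ch^2$ for $2\le k\le n_0$, where
$n_0$ is comparable to $h^{-2}$. So $S_{n_0}\ge x_0:=ch^2$. If $S_n\ge x$ with
$x\le1$, then \eqref{eq:flow} shows that $S_{n'}\ge2x$ for some
$n'\le n+C/x$. Applying this to $x=x_0,2x_0,4x_0,\dots$, we get $S_{n_1}\ge1$
for some
$$n_1~\le~n_0+\sum_{i\ge0}\frac{C}{2^ix_0}~\le~\frac C{h^2}~.$$
By \eqref{eq:flow} again, $\eps_k\ge c$ for all $k\ge n_1+3$. So
$S_n\ge c\,(n-n_1-2)$, and \eqref{eq:pi} proves the proposition with
$L_0:=4^{n_1}$.
\end{proof}

\section{Passing to the infinite book}\label{sec:order}

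In this section we prove Theorem~\ref{thm:main}. Now $\PP$ and $\EE$ refer to
the law of $\eta$ in the state $\av{\cdot}^\free$. Let $\theta_p$ be the
reflection $j\mapsto2p+1-j$. As a limit of symmetric ferromagnetic models, the
state is reflection positive \cite{FILS}. Thus for real local functions $F$ and
$F'$ of the spins with $j\le p$,
\begin{equation}\label{eq:rp}
\EE[F\cdot\theta_pF']^2~\le~\EE[F\cdot\theta_pF]\;\EE[F'\cdot\theta_pF']~.
\end{equation}

We will apply \eqref{eq:key} in an auxiliary wired square, which is not a part
of the book and serves only to define functions of $\eta$. To control the
right-hand side we introduce a local version of $a(s)$.

For $d\ge1$, take the box $\Lambda_{3d}+(s,0)$ with free boundary, in the field
equal to $h\eta_j$ on $(s-d,s+d]$ and to zero elsewhere. Let $\lambda_d(s)$ be
the factor by which the partition function changes when the field on $(s-d,s]$
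is reversed. By spin flip symmetry, reversing the field on $(s,s+d]$ gives the
same factor.

\begin{lem}\label{lem:lambda}
For all $s$ and $d\ge1$ we have $\EE[\lambda_d(s)^2]\le C\,(L_0/d)^c$.
\end{lem}

\begin{proof}
Put $s':=s+2d$. Consider the book over $\Lambda_M$ with $M$ large. Let $\EE_M$
be the average over its spine and $Z_0(\eta)$ the partition function of one
page. Let $\eta'$ be $\eta$ reversed on $(s,s']$, and put
$G:=Z_0(\eta')/Z_0(\eta)$.

We claim that for every $\eta$
\begin{equation}\label{eq:factor}
G~\ge~c\,\lambda_d(s)\,\lambda_d(s')~.
\end{equation}
By Lemma~\ref{lem:mix}(b), erasing the field outside $(s-d,s'+d]$ changes $G$ by
a bounded factor. After that, reversing the field on $(s,s']$ has the same
effect on the partition function as reversing it on both $(s-d,s]$ and
$(s',s'+d]$. We do these two reversals one after the other. By
Lemma~\ref{lem:mix}(b), they contribute factors comparable to $\lambda_d(s)$ and
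$\lambda_d(s')$. This proves \eqref{eq:factor}.

The law of $\eta$ is proportional to $Z_0(\eta)^3$, so the substitution
$\eta\mapsto\eta'$ gives $\EE_M[G^2]=\EE_M[G]$. By \eqref{eq:disorder},
$\EE_M[G]$ is the probability that every open cycle has an even number of
stitches of the third page over $(s,s']$. This fails if the book over
$\Lambda_d+(s,0)$ contains an open cycle twisted at $s$. Hence
$\EE_M[G^2]\le1-\pi(d)$. Using \eqref{eq:factor} and letting $M\to\infty$, we get
$$\EE\big[\lambda_d(s)^2\lambda_d(s')^2\big]~\le~C\,(1-\pi(d))~.$$
Finally, $\lambda_d(s')=\theta_{s+d}\lambda_d(s)$. By \eqref{eq:rp} with $F'=1$,
the left-hand side is at least $\E[\lambda_d(s)^2]^2$, and it remains to apply
Proposition~\ref{prop:screen}.
\end{proof}

Let $K$ be a large integer, to be chosen below, and let $K\le i_0<i_1$. Take the
wired square of Section~\ref{sec:fermi} with $n=2^{i_1+K+2}$. For
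$i_0\le i\le i_1$, impose the field equal to $h\eta_j$ on
$$I_i~:=~(2^{i-K},2^{i+K}]$$
and to zero elsewhere. Define the effective field on $B$ by
$$D_i~:=~\log\frac{\av{\mathbf 1_{\sigma_B=+1}}}{\av{\mathbf 1_{\sigma_B=-1}}}~,
\qquad\text{so that}\quad m=\tanh(D_i/2)~.$$
This is an odd function of the spins $\eta_j$, $j\in I_i$. The next two lemmas
show that it changes slowly with $i$ and is rarely small.

\begin{lem}\label{lem:step}
There is an absolute constant $C_0$, independent of $K$, such that
$|D_{i+1}-D_i|\le2C_0$ for every $\eta$ and all $i_0\le i<i_1$.
\end{lem}

\begin{proof}
We pass from $I_i$ to $I_{i+1}$ by erasing the field on one interval of the form
$P=(\ell,2\ell]$ and adding it on another. Each of them is at distance at least
$\ell$ from $B$. Such a change multiplies the weight of a configuration by a
positive function $F$ of the spins on $P\times\{1\}$. It therefore changes the
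effective field by
$$\log\av{F\mid\sigma_B=+1}-\log\av{F\mid\sigma_B=-1}~.$$
By Lemma~\ref{lem:mix}(a), this is bounded by an absolute constant $C_0$.
\end{proof}

\begin{lem}\label{lem:large}
For a suitable absolute constant $K$ and all $i_0\le i\le i_1$,
$$\PP\big(|D_i|\le C_0\big)~\le~C\,(L_0/2^i)^c~.$$
\end{lem}

\begin{proof}
Write $I_i=(\ell,\ell']$ and $\nu:=\nu_{2^i}$, and define $\delta>0$ by
$2\delta=\cosh^{-2}(C_0/2)$. If $s\le\ell$ or $s\ge\ell'$, then $a(s)=1$. By
Lemma~\ref{lem:walk}, these $s$ have total weight at most $C2^{-K}$. We fix $K$
so that this is at most $\delta$.

If $|D_i|\le C_0$, then $1-m^2\ge2\delta$, and \eqref{eq:key} implies
\begin{equation}\label{eq:bad}
\sum_{\ell<s<\ell'}\nu(s)\,a(s)^2~\ge~\delta~.
\end{equation}
For $\ell<s<\ell'$ put $d=d(s):=\min(s-\ell,\ell'-s)$. By spin flip symmetry,
$a(s)$ is the effect of reversing the field on the shorter of the intervals
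$(\ell,s]$ and $(s,\ell']$. That interval has length $d$. Within distance
$\min(d,\ell)$ from it, our model coincides with the one which defines
$\lambda_d(s)$. Since $d\le4^K\ell$ and $K$ is fixed, Lemma~\ref{lem:mix}(b)
gives $a(s)\le C\lambda_d(s)$.

We may assume that the exponent $c$ in Lemma~\ref{lem:lambda} is less than $1$.
As $\nu(s)\le C2^{-i}$, the expectation of the sum in \eqref{eq:bad} is at most
$$C\,2^{-i}\sum_{d=1}^{2^{i+K}}(L_0/d)^c~\le~C\,(L_0/2^i)^c~.$$
We conclude by Markov's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:large}, we can choose $i_0$ with $2^{i_0}\le CL_0$ so that,
for any $i_1$, with probability at least $7/8$ we have $|D_i|>C_0$ for all
$i_0\le i\le i_1$. On this event all the $D_i$ have the same sign, by
Lemma~\ref{lem:step}. So $\tau:=\operatorname{sign}D_{i_0}$ and
$\tau':=\operatorname{sign}D_{i_1}$ satisfy $\EE[\tau\tau']\ge3/4$.

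Put $W:=I_{i_0}$ and $p:=2^{i_1-K}$, with $i_1$ large. The function $\tau$
depends on the spins in $W$, which lies to the left of $p$, while $\tau'$
depends on spins with $j>p$. Since $|\tau'|\le1$, inequality \eqref{eq:rp} gives
$$\EE[\tau\cdot\theta_p\tau]~\ge~(3/4)^2~>~1/2~.$$

In a finite book, sample the spins by giving independent signs to the random
clusters. If no cluster meets both $W$ and $\theta_pW$, then flipping the
clusters which meet $W$ reverses $\tau$ and preserves $\theta_p\tau$. So the
expectation of $\tau\cdot\theta_p\tau$ is at most the probability that $W$ is
connected to $\theta_pW$. Taking a union bound and the infinite volume limit, we
get
$$\frac12~\le~\sum_{j\in W}\sum_{k\in\theta_pW}\av{\eta_j\eta_k}^\free~.$$
By the inequality of Messager and Miracle-Sol\'e \cite{MM}, the correlation
$\av{\eta_0\eta_r}^\free$ is non-increasing in $r\ge0$. The distance between $W$
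and $\theta_pW$ tends to infinity with $i_1$. Hence for every $r$
$$\av{\eta_0\eta_r}^\free~\ge~\frac1{2|W|^2}~\ge~\frac c{L_0^2}~\ge~\exp(-C/h^2)~.$$
This proves \eqref{eq:lro}. The plus state is extremal, so
$$(m^*)^2~=~\lim_{r\to\infty}\av{\eta_0\eta_r}^+~\ge~\inf_r\av{\eta_0\eta_r}^\free~,$$
and the lower bound in \eqref{eq:kondo} follows.

For the upper bound, take the book of Lemma~\ref{lem:susc} with
$n=\lfloor\exp(c/h^2)\rfloor$, and let $Y$ be the sum of its spine spins. By
Griffiths' inequalities, the event $\sigma_{B_1}=\sigma_{B_2}=\sigma_{B_3}$ has
probability at least $1/4$. Conditioned on this event, $Y^2$ has the same law as
in the finite book with plus boundary conditions. In that book the mean of $Y$
is at least $nm^*$. Therefore
$$(n\,m^*)^2~\le~4\,\av{Y^2}~\le~8n~,$$
which gives $m^*\le\exp(-c/h^2)$ for small $h$.
\end{proof}

\appendix
\section{A priori estimates}\label{sec:apriori}

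We use the following four known results.

\medskip\noindent
{\bf(A1)} \cite[Theorem 1.1]{DHN}. Consider the critical random cluster model
with cluster weight $2$ in a rectangle of bounded aspect ratio, with arbitrary
boundary conditions. The probability of an open crossing between two opposite
sides is bounded away from $0$ and $1$.

As usual, it follows that an annulus of fixed shape has no open crossing with
probability at least $c$, whatever the boundary conditions. By monotonicity, the
same holds for any subgraph of the annulus.

\medskip\noindent
{\bf(A2)} \cite[Section 5]{DHN}. Consider the same model in
$[-r,r]\times[0,r]$, with the bottom side free and the other three sides wired.
The origin is connected to the wired part with probability between $c\,r^{-1/2}$
and $C\,r^{-1/2}$.

\medskip\noindent
{\bf(A3)} \cite[Corollary 1.3]{DSS}. For a ferromagnetic Ising model on a finite
graph, in an arbitrary external field $g$,
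$$\av{\sigma_u\sigma_v}_g-\av{\sigma_u}_g\av{\sigma_v}_g~\le~\av{\sigma_u\sigma_v}_0~.$$

\medskip\noindent
{\bf(A4)} The Simon--Lieb inequality \cite{Si,Li}, in the form given in
\cite{DT}. For a ferromagnetic Ising model without field, a set of vertices $S$,
and vertices $u\in S$, $z\notin S$,
$$\av{\sigma_u\sigma_z}~\le~\sum_{x\in S,\ y\notin S}J_{xy}\,\av{\sigma_u\sigma_x}_S\,\av{\sigma_y\sigma_z}~.$$
Here $\av{\cdot}_S$ refers to the model restricted to $S$.

\medskip
The first consequence is that the effect of changing the field is local, up to a
bounded factor.

\begin{lem}\label{lem:mix}
Let $P$ be an interval of length $\ell$ in the bottom row of $\HH$, and let
$\rho\ge1$. Consider a finite ferromagnetic model in an arbitrary field, whose
graph coincides with $\HH$ at distances less than $\rho$ from $P$. The following
holds with a constant $\Theta$ which depends only on an upper bound for
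$\ell/\rho$.

\smallskip\noindent
{\rm(a)} Let $P'$ be a set of vertices at distance at least $\rho$ from $P$, and
let $F>0$ be a function of the spins in $P$. Then any two conditional
expectations of $F$, given the spins in $P'$, differ by a factor of at most
$\Theta$.

\smallskip\noindent
{\rm(b)} Suppose that two such models have the same field at distances less than
$\rho$ from $P$. Then a given change of the field on $P$ multiplies their
partition functions by numbers which differ by a factor of at most $\Theta$.
\end{lem}

\begin{proof}
Let $w(\xi,\xi')$ be the probability that the spins in $P$ and $P'$ are equal to
$\xi$ and $\xi'$. The FKG lattice condition is inherited by marginals \cite{KR}.
So the function
$$U(\xi,\xi')~:=~\log\frac{w(\xi,\xi')\,w(-,-)}{w(\xi,-)\,w(-,\xi')}$$
is increasing in both arguments, and $0\le U\le U(+,+)$.

Contract $P$ and $P'$ to two vertices. The joint law of their two spins is an
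Ising model with the coupling $U(+,+)/4$ and some fields. We can cancel these
fields by adding fields at the two vertices, and the covariance of the two spins
then becomes $\tanh(U(+,+)/4)$. By (A3), this is at most the probability that
the two vertices are connected in the random cluster model without field. That
probability is bounded away from $1$ by (A1), or by finite energy if $\rho$ is
small. Hence $U(+,+)$ is bounded in terms of $\ell/\rho$.

The conditional law of $\xi$ given $\xi'$ is proportional to
$w(\xi,-)\,e^{U(\xi,\xi')}$. So (a) holds with $\Theta=e^{2U(+,+)}$.

In (b), the two numbers are the expectations of one positive function $F$ of the
spins in $P$. Let $P'$ be the set of vertices at distance $\rho$ from $P$. By
the Markov property, the conditional expectations of $F$ given the spins in $P'$
are the same in the two models. So (b) follows from (a).
\end{proof}

The second consequence is that the spine is disordered below the scale
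$\exp(c/h^2)$.

\begin{lem}\label{lem:susc}
Consider the book whose pages are three wired squares of side $n\ge2$, with
separate vertices $B_1,B_2,B_3$, and with stitches over all of $[1,n]$. There is
$c_1>0$ such that if $h^2\log n\le c_1$, then for every $W\subset[1,n]$
$$\Big\langle\Big(\sum_{j\in W}\eta_j\Big)^2\Big\rangle~\le~2\,|W|~.$$
\end{lem}

\begin{proof}
Let $T_{jk}$ be the correlation of the spins at $(j,1)$ and $(k,1)$ in one wired
square without field, and put $d_j:=\min(j,n+1-j)$. If these two vertices are
connected, then the first is connected to distance $\min(|j-k|/3,d_j)$ and the
second to distance $\min(|j-k|/3,d_k)$. These connections lie in disjoint boxes,
so by monotonicity and (A2)
$$T_{jk}~\le~\frac C{1+|j-k|}+\frac C{\sqrt{d_jd_k}}~.$$
Here we used that $d_k\le|j-k|/3$ implies $d_j\le2|j-k|$, and likewise with $j$
and $k$ exchanged. Both kernels on the right have operator norm at most
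$C\log n$. So $\|3h^2T\|\le1/2$ if $c_1$ is small.

Put $\Gamma_{jk}:=\av{\eta_j\eta_k}$. For $j\ne k$, apply (A4) first with $S$
consisting of the spine site $j$, and then with $S$ equal to each page. This
gives $\Gamma_{jk}\le3h^2(T\Gamma)_{jk}$. Thus
$\Gamma\le\mathrm{Id}+3h^2T\Gamma$ entrywise. By iteration, $\Gamma$ is bounded
entrywise by $\sum_{p\ge0}(3h^2T)^p$, a matrix of norm at most $2$.
\end{proof}

\section{Estimates of harmonic measure}\label{sec:walk}

Recall that $\nu_y$ is the hitting distribution on the bottom row for the simple
random walk on $\{0,\dots,n\}^2$ started at $(0,y)$.

\begin{lem}\label{lem:walk}
For $1\le y\le n$, $0\le s\le n$ and $r\ge1$,
$$\nu_y(s)~\le~C/y~,\qquad\nu_y([r,n])~\le~C\,y/r~.$$
Moreover, $\nu_n([3n/8,5n/8])\ge c$ for $n\ge64$.
\end{lem}

\begin{proof}
Let the walk choose one of the four directions uniformly, and stay in place if
the move is impossible. This does not change $\nu_y$. The horizontal coordinate
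is then a simple random walk on $\ZZ$, folded onto $\{0,\dots,n\}$ with period
$2n+2$. It is independent of the number $\mathcal T$ of horizontal attempts made
before the bottom row is reached. Doob's inequality and the gambler's ruin
estimate for the vertical coordinate give, for $u\ge1$,
$$\PP(\mathcal T\le u)~\le~C\,u/y^2~,\qquad\PP(\mathcal T\ge u)~\le~C\,y/\sqrt u~.$$

After $u$ steps, the folded walk is at a given point with probability at most
$C(u+1)^{-1/2}+C/n$. It is in $[r,n]$ with probability at most $\min(1,u/r^2)$.
Averaging these bounds over $u=\mathcal T$ gives the first two inequalities. For
$y=n$ we have $n^2\le\mathcal T\le2n^2$ with probability at least $c$, and the
last inequality follows from the central limit theorem.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ba} R.~Z. Bariev.
Effect of linear defects on the local magnetization of a plane Ising lattice.
{\em Sov. Phys. JETP}, 50:613--618, 1979.

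\bibitem{Ca} J.~L. Cardy.
The Ising model in a random boundary field.
{\em J. Phys. A}, 24:L1315--L1319, 1991.

\bibitem{CZ} R.~Chatterjee and A.~Zamolodchikov.
Local magnetization in critical Ising model with boundary magnetic field.
{\em Modern Phys. Lett. A}, 9:2227--2234, 1994.

\bibitem{CCK} D.~Chelkak, D.~Cimasoni, and A.~Kassel.
Revisiting the combinatorics of the 2D Ising model.
{\em Ann. Inst. Henri Poincar\'e D}, 4:309--385, 2017.

\bibitem{CS} D.~Chelkak and S.~Smirnov.
Universality in the 2D Ising model and conformal invariance of fermionic observables.
{\em Invent. Math.}, 189:515--580, 2012.

\bibitem{DSS} J.~Ding, J.~Song, and R.~Sun.
A new correlation inequality for Ising models with external fields.
{\em Probab. Theory Related Fields}, 186:477--492, 2023.

\bibitem{DGT} H.~Duminil-Copin, C.~Garban, and V.~Tassion.
Long-range order for critical Book-Ising and Book-percolation.
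arXiv:2011.04644, 2020.

\bibitem{DHN} H.~Duminil-Copin, C.~Hongler, and P.~Nolin.
Connection probabilities and RSW-type bounds for the two-dimensional FK Ising model.
{\em Comm. Pure Appl. Math.}, 64:1165--1198, 2011.

\bibitem{DT} H.~Duminil-Copin and V.~Tassion.
A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model.
{\em Comm. Math. Phys.}, 343:725--745, 2016.

\bibitem{FILS} J.~Fr\"ohlich, R.~Israel, E.~H. Lieb, and B.~Simon.
Phase transitions and reflection positivity. I.
{\em Comm. Math. Phys.}, 62:1--34, 1978.

\bibitem{Gr} G.~Grimmett.
{\em The random-cluster model}. Springer, Berlin, 2006.

\bibitem{ITB} F.~Igl\'oi, L.~Turban, and B.~Berche.
Critical behaviour near multiple junctions and dirty surfaces in the two-dimensional Ising model.
{\em J. Phys. A}, 24:L1031, 1991. arXiv:cond-mat/0106626.

\bibitem{KC} L.~P. Kadanoff and H.~Ceva.
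Determination of an operator algebra for the two-dimensional Ising model.
{\em Phys. Rev. B}, 3:3918--3939, 1971.

\bibitem{KR} S.~Karlin and Y.~Rinott.
Classes of orderings of measures and related correlation inequalities. I.
{\em J. Multivariate Anal.}, 10:467--498, 1980.

\bibitem{Li} E.~H. Lieb.
A refinement of Simon's correlation inequality.
{\em Comm. Math. Phys.}, 77:127--135, 1980.

\bibitem{MP} B.~M. McCoy and J.~H.~H. Perk.
Two-spin correlation functions of an Ising model with continuous exponents.
{\em Phys. Rev. Lett.}, 44:840--844, 1980.

\bibitem{MM} A.~Messager and S.~Miracle-Sol\'e.
Correlation functions and boundary conditions in the Ising ferromagnet.
{\em J. Stat. Phys.}, 17:245--262, 1977.

\bibitem{Si} B.~Simon.
Correlation inequalities and the decay of correlations in ferromagnets.
{\em Comm. Math. Phys.}, 77:111--126, 1980.

\bibitem{Sm} S.~Smirnov.
Conformal invariance in random cluster models. I. Holomorphic fermions in the Ising model.
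{\em Ann. of Math. (2)}, 172:1435--1467, 2010.

\bibitem{SMP} J.-M. St\'ephan, G.~Misguich, and V.~Pasquier.
R\'enyi entropy of a line in two-dimensional Ising models.
{\em Phys. Rev. B}, 82:125455, 2010.

\bibitem{Ts} A.~M. Tsvelik.
Majorana fermion realization of a two-channel Kondo effect in a junction of three quantum Ising chains.
{\em Phys. Rev. Lett.}, 110:147202, 2013.

\end{thebibliography}

\end{document}
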